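\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ov}[1]{\overline{#1}}
\newtheorem{thm}{Theorem}[section]
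\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\title[Deforming congruence ball quotients]{Congruence ball quotients
deform to finitely many commensurability classes of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Fix $n\ge2$. We prove that the lattices in $\PU(n,1)$ reached from
congruence lattices by a nontrivial variation of the cone angles along
reflection mirrors lie in finitely many commensurability classes. The
starting lattice ranges over all fields, Hermitian forms and levels.
Every nonarithmetic Deligne--Mostow class with $n\ge2$ arises in this
way. We also prove that only finitely many maximal arithmetic lattices,
up to conjugacy, have a finite-index subgroup, congruence or not, with
an infinitesimal deformation of this kind.
\end{abstract}
\maketitle

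\section{Introduction}

Gromov and Piatetski-Shapiro \cite{GPS} turned the infinite supply of
arithmetic real hyperbolic manifolds into infinitely many
commensurability classes of nonarithmetic ones. No such result is known
for $\PU(n,1)$ with $n\ge2$. The list in $\PU(2,1)$ consists of the
twenty-two classes of Deraux, Parker and Paupert \cite{DPP} and a class
found recently by Yu \cite{Yu}. In $\PU(3,1)$ there is one class due to
Deligne and Mostow \cite{DM} and one due to Deraux \cite{Deraux}.

A basic source of these examples is a change of cone angles. One fixes a
variety and a divisor, varies a complex hyperbolic structure on the
complement, and looks for parameters at which the completion is an
orbifold. This is Thurston's description \cite{Thurston} of the lattices
of Mostow \cite{Mostow80,Mostow86} and Deligne--Mostow \cite{DM}; see
also \cite{Kojima}. Couwenberg, Heckman and Looijenga \cite{CHL} do the
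same for reflection arrangements, extending the work of Hirzebruch
\cite{Hirz} and Barthel--Hirzebruch--H\"ofer \cite{BHH}.

The Deligne--Mostow families pass through congruence lattices, and the
divisors along which the angles vary are mirrors of those lattices.
There are infinitely many arithmetic ball quotients with mirrors, and
each has infinitely many congruence covers. The angles along different
components in a cover can be prescribed separately. This suggests a
complex counterpart of \cite{GPS}: deform all of these quotients and
collect the lattices that appear. We prove that only finitely many
commensurability classes appear.

Put $G=\PU(n,1)$ and $\g=\Lie G$. For a lattice $\Gamma_0\subset G$, let
$\cM$ be the set of mirrors of its complex reflections, and let
$\B^\circ$ be the complement of their union in $\B^n$. For
$\Gamma\subset\Gamma_0$ of finite index, write
\[
 U_\Gamma=\Gamma\backslash\B^\circ,\qquad
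 \pi_\Gamma=\pi_1^{\mathrm{orb}}(U_\Gamma),\qquad
 \rho_\Gamma\colon\pi_\Gamma\to\Gamma\subset G .
\]
All mirrors of $\Gamma_0$ are removed, even if $\Gamma$ is torsion-free.
A lattice $\Lambda\subset G$ is a \emph{cone deformation} of
$(\Gamma_0,\Gamma)$ if it is the image of a homomorphism
$\rho\colon\pi_\Gamma\to G$ with the following two properties.
\begin{enumerate}
\item Some irreducible component of $\Hom(\pi_\Gamma,\PGL_{n+1}(\C))$
contains both $\rho$ and $\rho_\Gamma$.
\item There is a $\rho$-equivariant holomorphic map from the universal
cover of $\B^\circ$ to $\B^n$ whose image has full measure.
\end{enumerate}
The deformation is \emph{nontrivial} if $\rho$ is not conjugate to
$\rho_\Gamma$ in $\PGL_{n+1}(\C)$. We call $\Gamma_0$ \emph{flexible} if
$H^1(\pi_\Gamma,\g)\ne0$ for some finite-index subgroup $\Gamma$, with
$\pi_\Gamma$ acting through $\Ad\rho_\Gamma$.

\begin{thm}\label{thm:main}
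Let $n\ge2$. The nontrivial cone deformations of all pairs
$(\Gamma_0,\Gamma)$, where $\Gamma_0\subset\PU(n,1)$ is arithmetic and
$\Gamma\subset\Gamma_0$ is a congruence subgroup, lie in finitely many
commensurability classes.
\end{thm}

The first step does not need the congruence hypothesis.

\begin{thm}\label{thm:flexible}
Let $n\ge2$. There are only finitely many conjugacy classes of flexible
maximal arithmetic lattices in $\PU(n,1)$.
\end{thm}

Theorem~\ref{thm:main} applies to all ten nonarithmetic Deligne--Mostow
classes with $n\ge2$. The hypergeometric representations in a given
dimension form an irreducible family, and the Schwarz map gives (2).
For $n=2$ the family contains the lattice with weights $(2,2,2,2,2)/5$,
which is a congruence group \cite{YY}. For $n=3$ it contains the lattice
with weights $(1,1,1,1,2,2)/4$, which is induced on a subball by the
congruence group of \cite{MY}.

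We do not decide whether $\PU(n,1)$ has infinitely many nonarithmetic
classes. Theorem~\ref{thm:main} says nothing about deformations that
exist only on noncongruence covers, or along divisors that are not
mirrors. In particular, we do not claim that it covers the lattices of
\cite{Deraux,Yu}.

An infinitesimal deformation assigns to each mirror a real number, the
rate of change of its angle. These numbers satisfy a linear equation
that expresses the value on one mirror through the values on the mirrors
crossing it. The equation is an infinitesimal relative of the
proportionality conditions in \cite{BHH}; compare the quadratic form of
de Borbon and Panov \cite{dBP}. We derive it from cycles with local
coefficients, as in \cite{FM}, and use it twice.

First, together with the Hodge index theorem it forces the mirrors to
have density at least $(n-1)/(n+1)$. This holds for every flexible
lattice, arithmetic or not. The arithmetic Margulis lemma of Fr\k{a}czyk,
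Hurtado and Raimbault \cite{FHR} then gives Theorem~\ref{thm:flexible}.
This use of their lemma follows the proofs by Fisher--Hurtado \cite{FH}
and Raimbault \cite{Raimbault} of the finiteness of maximal arithmetic
real reflection groups \cite{ABSW}.

Second, on the whole congruence tower the equation becomes a fixed-point
equation for a compact operator. Compactness comes from the dimension
argument of Sarnak--Xue \cite{SX} and Gowers \cite{Gowers}. Thus every
deformation descends to one fixed level. This bounds the covolume, and
Wang's finiteness theorem \cite{Wang} finishes the proof.

Section~\ref{sec:equation} derives the equation and
Section~\ref{sec:density} proves the density bound.
Section~\ref{sec:arithmetic} proves Theorem~\ref{thm:flexible}.
Section~\ref{sec:tower} treats the congruence tower, and
Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

Throughout, $n\ge2$ is fixed and commensurability is taken up to
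conjugation. We write $\g=\mathfrak{su}(n,1)$, and $\Gamma_Y$ for the
stabilizer of $Y$ in $\Gamma$.

\section{The mirror equation}
\label{sec:equation}

In this section and the next, $\Gamma_0$ is an arbitrary lattice in $G$.

\subsection{Mirrors in a finite cover}

Call $\Gamma\subset\Gamma_0$ \emph{small} if it is normal, of finite
index and torsion-free, and its cusp stabilizers are unipotent. Every
finite-index subgroup contains a small one, by Selberg's lemma and
\cite{Hummel}. Fix a small $\Gamma$ and put $X=\Gamma\backslash\B^n$.

Let $M\in\cM$. By \cite[Lemma~2.1]{Yu} and its proof, distinct
$\Gamma$-translates of $M$ are disjoint, and
$D_M=\Gamma_M\backslash M$ is a finite-volume component of the fixed
locus of an element of $\Gamma_0/\Gamma$. Hence the $D_M$ are finitely
many smooth algebraic hypersurfaces of $X$. For a mirror $M'\ne M$
meeting $M$, put
\[
 D_{M,M'}=(\Gamma_M\cap\Gamma_{M'})\backslash(M\cap M').
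\]
By disjointness of translates, $\Gamma_M\cap\Gamma_{M'}$ is the full
stabilizer of $M\cap M'$ in $\Gamma$.

Let $L$ be the tautological line bundle, so that $K_X=(n+1)L$. The normal
bundle of $D_M$ is $L^{-1}$ twisted by a flat bundle. For a quotient $Y$
of a $k$-dimensional subball, let $v(Y)$ be the integral of the $k$-th
power of the invariant Chern form of $L$. A point has volume one. A power
of $L$ extends to an ample bundle on the minimal compactification, which
adds finitely many cusps to $X$, and these volumes are the corresponding
degrees \cite{Mok,Mumford}.

For $n=2$ we also use the toroidal compactification $\ov X$. A cusp $c$
gives an elliptic curve $T_c$ with $T_c^2=-d_c<0$. The closure $\ov D_M$
is smooth and transverse to the boundary, and $\ov D_M^2=-v(D_M)$ by
adjunction. For a $\Gamma$-invariant function $a$ on $\cM$, set
\[
 s_c(a)=\sum_{M'}a(M'),
\]
summed over the $\Gamma_c$-orbits of mirrors having $c$ on their boundary.

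\subsection{Residues}

Let $\Pi_M$ be the orthogonal projection of $\C^{n,1}$ onto the polar
line of $M$. Put
\[
 P_M=i\Bigl(\Pi_M-\frac{I}{n+1}\Bigr)\in\g,\qquad
 (P,Q)=-\tr(PQ),\qquad \kappa(M,M')=\tr(\Pi_M\Pi_{M'}).
\]
Then $(P_M,P_{M'})=\kappa(M,M')-1/(n+1)$. For intersecting mirrors,
$\kappa\in[0,1]$ is the squared cosine of their angle. Let $m_M$ denote a
positive meridian of $M$ in $\pi_1(\B^\circ)=\ker\rho_\Gamma$.

\begin{lem}\label{lem:residue}
For $u\in H^1(\pi_\Gamma,\g)$ there is a $\Gamma$-invariant function
$a\colon\cM\to\R$ with $u(m_M)=a(M)P_M$. The map $u\mapsto a$ is
injective and $\Gamma_0/\Gamma$-equivariant.
\end{lem}

\begin{proof}
A cocycle restricts to a $\Gamma$-equivariant homomorphism
$H_1(\B^\circ,\Z)\to\g$ that depends only on its class. Thus $u(m_M)$ is
fixed by $\Gamma_M$. The Zariski closure of $\Gamma_M$ contains
$\SU(n-1,1)$, whose fixed space in $\g$ is $\R P_M$. This defines $a$,
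and equivariance is immediate. The meridians generate
$H_1(\B^\circ,\Z)$, so if $a=0$ then $u$ comes from $H^1(\Gamma,\g)$.
This group vanishes by Weil \cite{Weil} and Garland--Raghunathan
\cite[Theorem~1.10]{GR}.
\end{proof}

We call $a$ the \emph{residue} of $u$.

\begin{prop}\label{prop:equation}
For every $M\in\cM$, a residue $a$ satisfies
\begin{equation}\label{eq:mirror}
 n\,a(M)\,v(D_M)=
 \sum_{M'}\bigl((n+1)\kappa(M,M')-1\bigr)a(M')\,v(D_{M,M'})
 +\sum_c\frac{s_c(a)}{2d_c}.
\end{equation}
The first sum runs over the $\Gamma_M$-orbits of mirrors $M'\ne M$ that
meet $M$. The second is present only for $n=2$, and runs over the cusps
of $D_M$.
\end{prop}

\begin{proof}
Suppose first that $n\ge3$. The singular set of $\bigcup D_M$ has real
codimension four, so removing it does not change $H^2(X,\g)$. The Gysin
sequence therefore gives
\[
 \sum_{M\in\Gamma\backslash\cM}a(M)\,[D_M]\otimes P_M=0
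 \quad\text{in }H^2(X,\g).
\]
Restrict this relation to $D_M$ and pair it with the flat section $P_M$.
In $H^2(D_M,\R)$ we obtain
\[
 -\frac{n}{n+1}a(M)c_1(L)+
 \sum_{M'}\Bigl(\kappa(M,M')-\frac1{n+1}\Bigr)a(M')[D_{M,M'}]=0 .
\]
Since $\dim D_M\ge2$, a curve cut out by $n-2$ general sections of a
power of $L$ avoids the cusps. Evaluation on it gives \eqref{eq:mirror}.

Now let $n=2$. Take a thin tubular neighborhood of $\ov D_M$ in $\ov X$,
and remove all mirrors and boundary curves from it. Loops in the
resulting set have holonomy in $\Gamma_M$. Hence $x\mapsto(u(x),P_M)$ is
a homomorphism on its first homology. A general smooth perturbation of
$\ov D_M$ gives the homology relation
\[
 \ov D_M^2\cdot m_M+\sum_{M'}m_{M'}+\sum_c z_c=0,
\]
where $z_c$ is the positive meridian of $T_c$. Applying the homomorphism,
\[
 -\frac23a(M)v(D_M)+\sum_{M'}\Bigl(\kappa(M,M')-\frac13\Bigr)a(M')
 +\sum_c(u(z_c),P_M)=0 .
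\]
The last terms are computed in Lemma~\ref{lem:cusp}, and
\eqref{eq:mirror} follows.
\end{proof}

\subsection{The cusp term}

\begin{lem}\label{lem:cusp}
Let $n=2$, and let $c$ be a cusp on the boundary of $M$. Then
$(u(z_c),P_M)=s_c(a)/(6d_c)$.
\end{lem}

\begin{proof}
Write $z=z_c$, $d=d_c$, $s=s_c(a)$ and $P=P_M$. Near $T_c$ the mirrors
are fibers of the normal disc bundle. The complement of the mirrors and
of $T_c$ in this bundle has fundamental group generated by
$x,y,m_1,\ldots,m_k,z$, where the $m_j$ are meridians of the mirrors,
$z$ is central, and
\begin{equation}\label{eq:cusp-relation}
 [x,y]\,m_1\cdots m_k=z^d .
\end{equation}

Choose a basis in which the Hermitian form is antidiagonal with entries
one, the first vector spans $c$, and the second is polar to $M$. The
diagonals of a matrix give a grading $\g=\g_{-2}\oplus\cdots\oplus\g_2$.
In terms of matrix units, the elements of $\g_1$ and $\g_{-1}$ are
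\[
 X_w=wE_{12}-\ov wE_{23},\qquad W_w=-\ov wE_{21}+wE_{32}
 \qquad(w\in\C),
\]
and $\rho_\Gamma(z)=\exp Z$ with $Z=i\lambda E_{13}$,
$\lambda\in\R\setminus\{0\}$. Direct multiplication gives
\begin{equation}\label{eq:brackets}
 [Z,W_w]=\lambda[X_w,P],\qquad
 [X_w,W_{w'}]_{22}=w\ov{w'}-\ov ww',\qquad
 [X_w,X_{w'}]=(\ov ww'-w\ov{w'})E_{13}.
\end{equation}

For $g$ in the local fundamental group, centrality of $z$ gives
\begin{equation}\label{eq:central}
 (\Ad z-1)u(g)=(\Ad g-1)u(z).
\end{equation}
Here $(\Ad z-1)\g=[Z,\g]=\R(E_{11}-E_{33})\oplus\g_1\oplus\g_2$. Thus the
class of $u(z)$ in $\g/[Z,\g]$ is fixed by $\Gamma_c$, and hence by the
Heisenberg group. These invariants are spanned by $P$. Indeed, bracketing
with a nonzero $X_w$ is injective on $\g_{-2}$, and the middle pairing in
\eqref{eq:brackets} is nondegenerate. After changing $u$ by a coboundary
we may assume $u(z)=\mu P$. This does not affect $(u(z),P)$.

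Let $X_w$ and $X_{w'}$ be the $\g_1$-components of the logarithms of
$\rho_\Gamma(x)$ and $\rho_\Gamma(y)$. By \eqref{eq:central} and
\eqref{eq:brackets}, the elements $u(x)$ and $u(y)$ have no
$\g_{-2}$-component, and their $\g_{-1}$-components are
$(\mu/\lambda)W_w$ and $(\mu/\lambda)W_{w'}$. Applying $\rho_\Gamma$ to
\eqref{eq:cusp-relation} gives $\ov ww'-w\ov{w'}=i\lambda d$. Now
\[
 u([x,y])=\bigl(1-\Ad(xyx^{-1})\bigr)u(x)+\bigl(\Ad x-\Ad[x,y]\bigr)u(y)
\]
has $(2,2)$-entry
\[
 \frac\mu\lambda\bigl([X_w,W_{w'}]-[X_{w'},W_w]\bigr)_{22}=-2i\mu d .
\]
Each mirror through $c$ is a Heisenberg translate of $M$, so the
$(2,2)$-entries of the $u(m_j)$ add up to $2is/3$. Evaluating $u$ on
\eqref{eq:cusp-relation} and taking $(2,2)$-entries gives
\[
 -2i\mu d+\frac{2i}3s=\frac{2i}3\mu d .
\]
Therefore $\mu=s/(4d)$ and $(u(z),P)=2\mu/3=s/(6d)$.
\end{proof}

\section{The density of mirrors}
\label{sec:density}

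The \emph{mirror density}
\[
 \delta(\Gamma_0)=\frac1{v(X)}\sum_{M\in\Gamma\backslash\cM}v(D_M)
\]
does not depend on the small subgroup $\Gamma$.

\begin{thm}\label{thm:density}
Every flexible lattice $\Gamma_0\subset\PU(n,1)$ satisfies
\[
 \delta(\Gamma_0)\ge\frac{n-1}{n+1}.
\]
\end{thm}

\begin{proof}
Restriction to a finite-index subgroup is injective on cohomology with
real coefficients. So there are a small $\Gamma$ and a nonzero residue
$a$. Define a $\Gamma_0$-invariant function by
$b(M)=\max_{\gamma\in\Gamma_0}|a(\gamma M)|$. Apply \eqref{eq:mirror} at a
translate of $M$ where the maximum is attained. Since $\Gamma$ is normal,
and $|(n+1)\kappa-1|\le1+(n-1)\kappa$ on $[0,1]$, we get
\begin{equation}\label{eq:majorant}
 n\,b(M)v(D_M)\le
 \sum_{M'}\bigl(1+(n-1)\kappa(M,M')\bigr)b(M')v(D_{M,M'})
 +\sum_c\frac{s_c(b)}{2d_c}.
\end{equation}

Group the terms of the first sum according to $S=M\cap M'$. The volume
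$v(D_{M,M'})$ depends only on $S$. The reflections of $\Gamma_0$ whose
mirrors contain $S$ generate a finite group acting on the positive plane
polar to $S$. If this action is reducible, exactly two mirrors contain
$S$, and they are orthogonal. If it is irreducible, then
$\sum_{M'\supset S}b(M')\Pi_{M'}$ is a scalar on the plane by Schur's
lemma. In both cases
\[
 \sum_{M'\supset S,\ M'\ne M}b(M')\kappa(M,M')
 \le\frac12\sum_{M'\supset S,\ M'\ne M}b(M').
\]
Consequently \eqref{eq:majorant} implies
\begin{equation}\label{eq:crossing}
 I(M):=\sum_{M'}b(M')v(D_{M,M'})+\sum_c\frac{s_c(b)}{d_c}
 \ \ge\ \frac{2n}{n+1}\,b(M)v(D_M).
\end{equation}

For $n\ge3$, let $\Sigma$ be a smooth surface cut out by $n-2$ general
sections of a power of $L$. It avoids the cusps. Let $B$ be the
restriction of $\sum b(M)D_M$ to $\Sigma$, and divide intersection
numbers by the appropriate factor so that $L^2=v(X)$. For $n=2$, take
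$\Sigma=\ov X$ and
\[
 B=\sum_M b(M)\ov D_M+\sum_c\frac{s_c(b)}{d_c}T_c ,
\]
the last sum being over all cusps of $X$. Then $B\cdot T_c=L\cdot T_c=0$.
In either case the intersection of $B$ with the curve given by $D_M$ is
$I(M)-b(M)v(D_M)$. By \eqref{eq:crossing},
\[
 B^2\ge\frac{n-1}{n+1}\sum_M b(M)^2v(D_M),\qquad
 B\cdot L=\sum_M b(M)v(D_M).
\]
The Hodge index theorem and the Cauchy--Schwarz inequality give
\[
 B^2\,v(X)\le(B\cdot L)^2\le
 \Bigl(\sum_M v(D_M)\Bigr)\Bigl(\sum_M b(M)^2v(D_M)\Bigr).
\]
Since $b\ne0$, the assertion follows.
\end{proof}

\section{Arithmetic lattices with many mirrors}
\label{sec:arithmetic}

\subsection{Zariski-dense subgroups with bounded generators}

We give the space of closed subgroups of $G$ the Chabauty topology. A
limit of discrete subgroups has nilpotent identity component. For a
conjugation-invariant probability measure on this space, almost every
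subgroup is trivial or Zariski dense. For both facts see
\cite[\S2, in particular Theorem~2.9]{ABB}.

Fix a hyperplane $M_0$ and a point $o\in M_0$. If $M$ is a mirror of a
discrete group, let $\sigma_M$ be a reflection of that group in $M$ with
rotation angle in $[2\pi/3,\pi]$. Such a reflection exists in every
nontrivial finite cyclic group of reflections.

A density bound allows the mirrors to accumulate in a set of small
volume. The next lemma is used to exclude this.

\begin{lem}\label{lem:multiplicity}
Let discrete subgroups $\Delta_j$ converge to $\Delta$, and suppose that
$\Lie\Delta\subset\R P_{M_0}$. Then the number of mirrors of $\Delta_j$
within distance one of $o$ is bounded.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, there are distinct mirrors $M_j,M_j'$ of
$\Delta_j$ converging to the same hyperplane $M$. Let
$\mathfrak p_M\subset\g$ consist of the elements exchanging the polar
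line of $M$ and its orthogonal complement. It is a complex vector space
on which reflections in $M$ act by scalars. Write $M_j'=\exp(Y_j)M_j$
with $0\ne Y_j\in\mathfrak p_{M_j}$ and $Y_j\to0$. Then
\[
 \log[\sigma_{M_j},\sigma_{M_j'}]
 =(\alpha_j-1)(1-\beta_j)Y_j+O(|Y_j|^2),
\]
where the scalars $\alpha_j,\beta_j$ of the two reflections satisfy
$|\alpha_j-1|,|\beta_j-1|\ge\sqrt3$. Powers of these commutators converge
to a one-parameter subgroup of $\Delta$ generated by a nonzero element of
$\mathfrak p_M$. Such a matrix has rank two, whereas $P_{M_0}$ has rank
$n+1\ge3$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:dense}
Let $\Gamma_j\subset G$ be lattices with $\delta(\Gamma_j)\ge\delta_0>0$.
After passing to a subsequence and conjugating, there are tuples
$\gamma_j\in\Gamma_j^r$, with $r$ fixed, converging to a tuple that
generates a Zariski-dense subgroup of $G$.
\end{prop}

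\begin{proof}
Let $H=\Stab_G(M_0)$, and let $H'\cong\SU(n-1,1)$ be its derived group.
For a small $\Gamma\subset\Gamma_j$, the space
\[
 \coprod_{M\in\Gamma\backslash\cM}\Gamma_M\backslash\{g\in G:gM_0=M\}
\]
carries a finite $H$-invariant measure projecting to the volume on the
mirrors. Normalize it and push it forward by $g\mapsto g^{-1}\Gamma_jg$.
Let $\nu_j$ be the resulting measure on closed subgroups, and pass to a
weak limit $\nu$.

By Furstenberg's lemma \cite{Fur}, an $H'$-invariant probability measure
on a Grassmannian of $\g$ is supported on fixed points. Hence, for
$\nu$-almost every $\Delta$, the nilpotent group $\Delta^\circ$ is
normalized by $H'$. If $\Delta^\circ$ had no fixed point in $\B^n$, it
would fix exactly one or two boundary points. This is impossible, since
$H'$ has no finite orbit on the boundary. Its fixed set is therefore a
nonempty closed convex $H'$-invariant set, and so contains $M_0$. Thus
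$\Lie\Delta\subset\R P_{M_0}$.

By Lemma~\ref{lem:multiplicity}, almost every $\Delta$ has an open
neighborhood in which the discrete groups have boundedly many mirrors
within distance one of $o$. Finitely many of these neighborhoods cover a
set of $\nu$-measure greater than $1/2$. So there is a constant $C$ with
the following property for all large $j$. At least half of the mirror
volume consists of points lying within distance one of at most $C$
mirrors. Call these points good.

The good mirror volume in any ball of radius $1/2$ is at most a constant
$C'$, independent of $j$. Indeed, if the ball contains a good point, then
at most $C$ mirrors meet it. Integrate this bound over the center of the
ball and use $\delta(\Gamma_j)\ge\delta_0$. It follows that the points
within distance $1/2$ of a mirror make up a proportion at least $\eta>0$
of $\Gamma_j\backslash\B^n$, with $\eta$ independent of $j$.

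Now let $\mu_j$ be the $G$-invariant probability measure on the
conjugates of $\Gamma_j$, and pass to a weak limit $\mu$. The reflections
with angle in $[2\pi/3,\pi]$ and mirror within distance $1/2$ of $o$ form
a compact set not containing the identity. The subgroups meeting this set
form a closed set of $\mu_j$-measure at least $\eta$, hence of
$\mu$-measure at least $\eta$. The support of $\mu$ therefore contains a
Zariski-dense subgroup. It is a limit of conjugates of the $\Gamma_j$,
and finitely many of its elements generate a Zariski-dense subgroup.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flexible}}

The arithmetic Margulis lemma \cite[Theorem~3.1]{FHR} provides
$\varepsilon=\varepsilon(G)>0$ with the following property. If $\Gamma$
is an arithmetic lattice with adjoint trace field $k$, then the elements
of $\Gamma$ moving a given point by at most $\varepsilon[k:\Q]$ generate
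a virtually nilpotent group.

Suppose that $\Gamma_j$ are pairwise nonconjugate flexible maximal
arithmetic lattices, with trace fields $k_j$. Theorem~\ref{thm:density}
and Proposition~\ref{prop:dense} give convergent tuples $\gamma_j$.
Absolute irreducibility on $\g$ is an open condition on tuples, and an
irreducible discrete subgroup is Zariski dense. Thus $\gamma_j$ generates
a Zariski-dense subgroup for large $j$. The arithmetic Margulis lemma
shows that $[k_j:\Q]$ is bounded.

For a fixed word $w$, the numbers $\tr\Ad w(\gamma_j)$ converge. They are
algebraic integers of bounded degree. Their other conjugates are traces
in a compact group, and so are bounded by $\dim G$. Hence they take
finitely many values and are eventually constant. Finitely many words
determine the character of a matrix tuple, so the tuples $\Ad\gamma_j$
are eventually conjugate in $\operatorname{GL}(\g)$. By Zariski density
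the $\gamma_j$ are then related by automorphisms of $G$. The outer
automorphism group is finite. After passing to a subsequence and
conjugating, all $\Gamma_j$ contain one Zariski-dense subgroup $\Theta$.

The adjoint traces of $\Theta$ are unbounded. An embedding of the totally
real field $k_j$ that fixes them must therefore be the identity. So they
generate $k_j$, and $k=k_j$ is independent of $j$. By Burnside's theorem,
the $\Q$-span $A$ of $\Ad\Theta$ is a $k$-form of $\End(\g)$ and equals
the $\Q$-span of $\Ad\Gamma_j$. Let $\cO$ and $\cO_j$ be the $\Z$-spans
of $\Ad\Theta$ and $\Ad\Gamma_j$. Integrality of traces gives
\[
 \cO\subset\cO_j\subset\cO^\vee,
\]
where $\cO^\vee$ is the dual of the full lattice $\cO\subset A$ for the
form $\operatorname{Tr}_{k/\Q}\tr(xy)$. There are thus finitely many
possibilities for $\cO_j$. The group $\{g\in G:\Ad g\in\cO_j^\times\}$ is
an arithmetic lattice containing $\Gamma_j$, and equals $\Gamma_j$ by
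maximality. This contradicts the choice of the $\Gamma_j$.\qed

\section{The congruence tower}
\label{sec:tower}

Let $\Gamma_0$ be a maximal arithmetic lattice with trace field $k$. Let
$\bG$ be the associated simply connected $k$-group. It is $\SU(n,1)$ at
one real place and compact at the others, and $\Gamma_0$ lies in the
$k$-points of its adjoint group. For a compact open subgroup
$K\subset\bG(\A_f)$, let $\Gamma(K)$ be the image of $\bG(k)\cap K$ in
$G$. A \emph{congruence subgroup} is a lattice containing some
$\Gamma(K)$.

We use only groups $K=\prod_vK_v$ that are normalized by $\Gamma_0$ and
for which $\bG(k)\cap K$ is neat. They form a basis of neighborhoods of
the identity. For such $K$, maximality gives $\Gamma(K)\subset\Gamma_0$,
and $\Gamma(K)$ is small. Fix one such $K$, and identify
$\Gamma^*=\Gamma(K)$ with $\bG(k)\cap K$. By strong approximation
\cite[Theorem~7.12]{PR}, it is dense in $K$.

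\subsection{Products of averaging operators}

For a closed subgroup $J\subset K$, let $\cE_J$ be the orthogonal
projection of $L^2(K)$ onto the right $J$-invariant functions.

\begin{lem}\label{lem:compact}
Let $\mathbf A,\mathbf B$ be connected $k$-subgroups that generate $\bG$.
Put $A=K\cap\mathbf A(\A_f)$ and $B=K\cap\mathbf B(\A_f)$. Then
$\cE_A\cE_B$ is compact.
\end{lem}

\begin{proof}
For some $\ell$ the product map
$p\colon Y=(\mathbf A\times\mathbf B)^\ell\to\bG$ is dominant. It is then
smooth on a dense open subset $Y^\circ$. We have
$(\cE_A\cE_B)^\ell=\bigotimes_vT_v$, where $T_v$ is convolution with the
image $\lambda_v$ of the Haar probability measure of
$(A_v\times B_v)^\ell$. Each $T_v$ has norm one and fixes the constants.
Since $Y^\circ$ has full measure, $\lambda_v$ is absolutely continuous,
and $T_v$ is compact.

Let $q$ be the size of the residue field at $v$. For almost all $v$ we
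have smooth integral models, with $K_v=\bG(\cO_v)$, and $p$ is smooth on
the reduction of $Y^\circ$. The complement of $Y^\circ(\F_q)$ in
$Y(\F_q)$ has proportion $O(1/q)$. Each fiber of $p$ in $Y^\circ(\F_q)$
has $O(q^{\dim Y-\dim\bG})$ points. By Hensel's lemma, $\lambda_v$ is the
sum of a measure with density $O(1)$ and a measure of mass $O(1/q)$, with
constants independent of $v$.

By Plancherel's formula, a function $\varphi$ on $K_v$ acts on an
irreducible representation $\tau$ with norm at most
$\|\varphi\|_2/\sqrt{\dim\tau}$. For large $q$, the group $K_v$ is
topologically perfect and its only finite simple quotient is $\bG(\F_q)$
modulo its center. Jordan's theorem then shows that the least dimension
of a nontrivial $\tau$ tends to infinity with $q$. Hence the norm of
$T_v$ on the orthogonal complement of the constants tends to zero.

Given $\epsilon>0$, it follows that $\bigotimes_vT_v$ has norm less than
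$\epsilon$ on all but finitely many irreducible representations of $K$.
So $(\cE_A\cE_B)^\ell$ is compact. The self-adjoint operator
$\cE_A\cE_B\cE_A=(\cE_A\cE_B)(\cE_A\cE_B)^*$ has a compact power, and is
therefore compact. Thus $\cE_A\cE_B$ is compact.
\end{proof}

For a mirror $M$, let $K_M$ be the closure of $\Gamma^*_M$ in $K$. For a
cusp $c$, let $K_c$ be the closure of $\Gamma^*_c$.

\begin{lem}\label{lem:pairs}
The operators $\cE_{K_M}\cE_{K_{M'}}$, for $M\ne M'$, and
$\cE_{K_M}\cE_{K_c}$ are compact.
\end{lem}

\begin{proof}
Let $\mathbf H_M$ be the derived group of the centralizer of $\sigma_M$
in $\bG$. It is a simply connected, absolutely almost simple $k$-group,
equal to $\SU(n-1,1)$ at the noncompact place. Strong approximation gives
$K_M\supset K\cap\mathbf H_M(\A_f)$. Similarly,
$K_c=K\cap\mathbf N_c(\A_f)$, where $\mathbf N_c$ is the unipotent
radical at $c$.

A connected subgroup of $G$ containing $\SU(n-1,1)$ has no fixed point on
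the boundary. It therefore preserves $M$ or equals $G$; see \cite{CG}.
Neither $\mathbf H_{M'}$ nor $\mathbf N_c$ preserves $M$. So each of them
generates $\bG$ together with $\mathbf H_M$. Now apply
Lemma~\ref{lem:compact}, using
$\cE_J=\cE_J\cE_{J'}=\cE_{J'}\cE_J$ for $J'\subset J$.
\end{proof}

\subsection{Stabilization of the infinitesimal deformations}

\begin{prop}\label{prop:level}
There is a group $\Gamma_1=\Gamma(K_1)$ such that $\Gamma_1/\Gamma$ acts
trivially on $H^1(\pi_\Gamma,\g)$ for every
$\Gamma=\Gamma(K')\subset\Gamma_1$.
\end{prop}

\begin{proof}
Let $M_1,\ldots,M_t$ represent the $\Gamma^*$-orbits in $\cM$. Let $a$ be
a residue for $\Gamma=\Gamma(K')$, with $K'\subset K$. The function
$\gamma\mapsto a(\gamma M_i)$ on $\Gamma^*$ extends to a locally constant
function $f_i$ on $K$, which is right $K_{M_i}$-invariant. The map
$a\mapsto f=(f_i)\in L^2(K)^t$ is injective.

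We rewrite \eqref{eq:mirror} in a form independent of $K'$. A star marks
the objects attached to $\Gamma^*$. Fix $M$ and put
$N=[\Gamma^*_M:\Gamma_M]$, so that $v(D_M)=Nv(D^*_M)$. The terms of the
first sum in \eqref{eq:mirror} belonging to the $\Gamma^*_M$-orbit of
$M'$ add up to
\[
 N\bigl((n+1)\kappa(M,M')-1\bigr)v(D^*_{M,M'})\int_{K_M}a(hM')\,dh .
\]
Here $h\mapsto a(hM')$ denotes the locally constant extension to $K$.

For $n=2$, fix a cusp $c$ of $D^*_M$. Let $w$ be the index of the center
of $\Gamma_c$ in the center of $\Gamma^*_c$, and let $m$ be the degree of
$T_c\to T_c^*$. Then $d_c=md^*_c/w$, and $N/w$ cusps of $D_M$ lie over
$c$. Each $\Gamma^*_c$-orbit of mirrors through $c$ splits into $m$
orbits under $\Gamma_c$. These cusps therefore contribute
\[
 \frac{N}{2d_c^*}\sum_{M'}\int_{K_M}\int_{K_c}a(hxM')\,dx\,dh ,
\]
where $M'$ runs over the $\Gamma^*_c$-orbits of mirrors through $c$.

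Divide by $nNv(D^*_M)$ and take $M=\gamma M_i$ with $\gamma\in\Gamma^*$.
Write each representative $M'$ attached to $M_i$ as $gM_j$, and let
$R(g)$ be right translation by $g$. The function $R(g)f_j$ is right
$K_{M'}$-invariant. We obtain an equation
\[
 f=\mathcal Kf ,
\]
first on the dense subset $\Gamma^*$ and hence on $K$. Each entry of the
matrix $\mathcal K$ is a finite linear combination of operators
\[
 \cE_{K_{M_i}}\cE_{K_{M'}}R(g)\quad(M'\ne M_i),\qquad
 \cE_{K_{M_i}}\cE_{K_c}R(g).
\]
Neither these operators nor their coefficients depend on $K'$.

By Lemma~\ref{lem:pairs}, $\mathcal K$ is compact. Thus the residues for
all $K'$ together span a finite-dimensional space. Each member of a basis
is invariant under some $\Gamma(K')$, so the whole space is invariant
under one group $\Gamma(K_1)$. Lemma~\ref{lem:residue} gives the
assertion.
\end{proof}

\section{Descent to a fixed level}
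\label{sec:proof}

We need the following standard uniqueness property of equivariant
holomorphic maps.

\begin{lem}\label{lem:unique}
Let $U$ be a smooth connected quasi-projective variety, and let
$\rho\colon\pi_1(U)\to G$. Two nonconstant $\rho$-equivariant holomorphic
maps $F,F'\colon\widetilde U\to\B^n$ coincide.
\end{lem}

\begin{proof}
The distance function on $\B^n\times\B^n$ is convex. Hence $d(F,F')$
descends to a plurisubharmonic function on $U$. At a puncture $t=0$ of an
algebraic curve in $U$, the Schwarz lemma bounds it by
$O(\log|\log|t||)$. It therefore extends subharmonically across the
punctures and is constant on each such curve. Thus it is constant on $U$.

Suppose the constant is positive. In negative curvature, the Hessian of
the distance function vanishes only on pairs of vectors tangent to the
connecting geodesic. So the image of $dF$ lies in a real line at every
point. Since $dF$ is complex linear, it vanishes, a contradiction.
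\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda=\rho(\pi_\Gamma)$ be a nontrivial cone deformation, and let
$F$ be the map in (2). If $H^1(\pi_\Gamma,\g)$ were zero, the component
in (1) would be the conjugacy class of $\rho_\Gamma$. Hence $\Gamma_0$ is
flexible.

Enlarge $\Gamma_0$ to a maximal lattice. This adds mirrors and replaces
$\pi_\Gamma$ by a group surjecting onto it. Flexibility and the
conditions (1) and (2) are preserved. By Theorem~\ref{thm:flexible},
there are finitely many possibilities for $\Gamma_0$ up to conjugacy. Fix
one, and take $\Gamma_1$ as in Proposition~\ref{prop:level}. Replace
$\Gamma$ by a subgroup $\Gamma(K')\subset\Gamma\cap\Gamma_1$. This
preserves (1) and (2), and replaces $\Lambda$ by a subgroup of finite
index.

\emph{The representation extends to level $\Gamma_1$.} The finite group
$\Gamma_1/\Gamma=\pi_{\Gamma_1}/\pi_\Gamma$ acts on the character scheme
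of $\pi_\Gamma$ in $\PGL_{n+1}(\C)$ and fixes $[\rho_\Gamma]$. The
representation $\rho_\Gamma$ is Zariski dense, so the Zariski tangent
space at this point is $H^1(\pi_\Gamma,\g)\otimes\C$. The action on it is
trivial by Proposition~\ref{prop:level}. In characteristic zero, a finite
group acting trivially on the tangent space acts trivially on the local
ring. It therefore fixes pointwise every irreducible component through
$[\rho_\Gamma]$. By (1), it fixes $[\rho]$.

The representation $\rho$ is also Zariski dense. Thus for each
$g\in\pi_{\Gamma_1}$ there is a unique $\rho_1(g)\in\PGL_{n+1}(\C)$ with
\[
 \rho(gxg^{-1})=\rho_1(g)\rho(x)\rho_1(g)^{-1}\qquad(x\in\pi_\Gamma).
\]
Uniqueness makes $\rho_1$ a homomorphism extending $\rho$. Each
$\rho_1(g)$ normalizes $\Lambda$, and so preserves the Hermitian form up
to a real scalar. The scalar is positive because $n\ge2$. Hence
$\Lambda_1=\rho_1(\pi_{\Gamma_1})$ is a lattice in $G$ containing
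$\Lambda$ with finite index.

\emph{The covolume is bounded.} For $g\in\pi_{\Gamma_1}$, the map
$\rho_1(g)^{-1}\circ F\circ g$ is $\rho$-equivariant. It equals $F$ by
Lemma~\ref{lem:unique}. So $F$ induces a holomorphic map
\[
 U_{\Gamma_1}\longrightarrow\Lambda_1\backslash\B^n
\]
whose image has full measure. Cover a smooth normal crossings
compactification of $U_{\Gamma_1}$ by finitely many polydiscs, each
relatively compact in a coordinate chart. The chart meets $U_{\Gamma_1}$
in a product of discs and punctured discs. By the Schwarz lemma, the
pullback of the volume form of $\B^n$ is at most a constant, depending
only on $n$, times the Poincar\'e volume form of this product. The latter
has finite integral over the smaller polydisc. Therefore
\[
 v(\Lambda_1\backslash\B^n)\le C(U_{\Gamma_1}),
\]
where the constant does not depend on $\Gamma$, $\rho$ or $F$.

Wang's theorem \cite{Wang} states that a connected simple Lie group that
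is noncompact and not locally isomorphic to $\operatorname{SL}_2(\R)$ or
$\operatorname{SL}_2(\C)$ has only finitely many conjugacy classes of
lattices of covolume below a given bound. Thus there are finitely many
possibilities for $\Lambda_1$ up to conjugacy, and finitely many for the
commensurability class of $\Lambda$.
\end{proof}

\begin{rmk}
The congruence hypothesis enters only through
Proposition~\ref{prop:level}. For a flexible maximal arithmetic lattice,
the same proof works for all finite-index subgroups as soon as the
solutions of \eqref{eq:mirror}, taken over all small subgroups, span a
finite-dimensional space. We do not know whether they always do. By
Theorem~\ref{thm:flexible}, this question concerns only finitely many
lattices in each dimension.
\end{rmk}

\end{document}
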